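# From cylinders to beads: the global nonlocal Delaunay family, fractional catenoids, and vortex rows

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ and $s\in(0,1)$ we construct a connected family of periodic hypersurfaces of constant fractional mean curvature in $\mathbb R^n$. It starts at a cylinder, contains unduloids of every neck-to-bulge ratio, pinches off along a Lawson cone, and continues to a row of small, almost round beads. This solves a problem of Cabré, Fall and Weth. Blowing up the neck gives fractional catenoids for all $n$ and $s$. The construction also applies to Riesz and logarithmic potentials. In particular, it joins a uniform vortex layer to a row of point vortices through steady Euler patches.

## 1. Results

### Previous work

The fractional mean curvature of $E\subset\mathbb R^n$ at $z\in\partial E$ is
$$H_s(z)=\mathrm{p.v.}\int (1-2\chi_E(z'))\,|z-z'|^{-n-s}\,dz' .$$

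**Delaunay surfaces.** Dávila, del Pino, Dipierro and Valdinoci [1] minimized a periodic fractional perimeter among sets of revolution with even, decreasing profiles. Cabré, Csató and Mas [2] developed this variational theory, and [3] treats large volume. Cabré, Fall, Solà-Morales and Weth [4, 5] constructed local branches near a cylinder, and Cabré, Fall and Weth [6] constructed rows of widely separated near-spheres. The last paper states that "it is an open problem to establish the existence of global continuous branches of nonlocal Delaunay cylinders and to study their limiting configurations."

**Catenoids.** Dávila, del Pino and Wei [7] constructed a fractional catenoid and a two-sheeted $s$-minimal surface in $\mathbb R^3$, for $s$ close to $1$. To my knowledge, existence for general $n$ and $s$ has remained open. See [8] for a recent list of known examples.

**Vortex rows.** In 1981, Pierrehumbert and Widnall [9] and Saffman and Szeto [10] computed steady vortex patches leading from a row of point vortices to a uniform layer. I know of no existence proof for this family. The closest rigorous results concern other configurations. They give global curves of regular patches [11, 12] and individual patches with corners [13, 14], but no continuation through a change of topology.

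None of these three problems is considered in [1].

### Statements

Write $z=(x,y)\in\mathbb R\times\mathbb R^d$, $d=n-1$, $r=|y|$, and let $e$ be the first basis vector of $\mathbb R^d$. Let $\mathcal X_L$ be the set of even, $2L$-periodic Lipschitz functions $h\ge0$ satisfying
$$-2x\le h'(x)\le0\quad\text{a.e. on }(0,L),\tag{1}$$
with the uniform topology. For $h\ne0$ put
$$f=\sqrt h,\quad E=E_h=\{|y|<f(x)\},\quad R=f(0),\quad q=(0,Re),\quad \ell=\sup\{x\in[0,L]:f(x)>0\}.$$
Then $B_R\subset E\subset Z_R:=\{|y|<R\}$. For $L=\pi$ define
$$\tau(h)=\frac{f(\pi)}{f(0)}+\frac\ell\pi-1,\qquad \tau(0)=-1.$$
If $\tau>0$, then $\tau$ is the neck-to-bulge ratio. If $\tau<0$, then $E$ is a row of separated beads. If $\tau=0$, the beads touch at points of the axis.

Fix $\alpha\in[0,n)\cup(n,n+1)$. We call $E$ an *equilibrium* in the following cases.

* For $\alpha=n+s$: away from touching points, $\partial E$ is $C^\infty$ and $H_s$ is constant.
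* For $\alpha<n$: $E=\{U>0\}$ and $U=0$ on $\partial E$, where
$$U(z)=\lim_{T\to\infty}\int_{E\cap\{|x'|<T\}}[K(z-z')-K(q-z')]\,dz'.$$
Here $K(z)=|z|^{-\alpha}$, or $K(z)=-\log|z|$ if $\alpha=0$.

By [7], there is a unique $\beta_{n,s}\in(0,\infty)$ for which the Lawson cone $\{|y|<\beta_{n,s}|x|\}$ has $H_s=0$ away from its vertex.

**Theorem 1.** There is a compact connected set $\mathcal C\subset\mathcal X_\pi$ containing $0$ whose nonzero elements are equilibria, with the following properties.

1. $\mathcal C$ contains exactly one cylinder. Its radius $R_*$ is the unique zero of the function (10) below.
2. The function $\tau$ is continuous on $\mathcal C$ and takes every value in $[-1,1]$.
3. If $R$ is small, the central bead $\Omega$ satisfies $B_R\subset\Omega\subset B_{CR}$ and $|\Omega\setminus B_R|\le CR^{\alpha+2}|B_R|$.
4. If $\tau=0$, then as $x\downarrow0$ the ratio $f(\pi-x)/x$ tends to $\beta_{n,s}$ when $\alpha=n+s$, and to $\sqrt{n-1}$ when $\alpha=n-2$.
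5. If $\alpha<n-1$, then $\partial E$ is $C^1$ away from touching points.

**Theorem 2.** For every $n\ge2$ and $s\in(0,1)$ there are two sets of the form $\{|y|<\varphi(|x|)\}$ whose boundaries are smooth, properly embedded, and satisfy $H_s=0$:

* a catenoid, diffeomorphic to $\mathbb R\times S^{n-2}$, with neck radius $1$;
* a surface with two sheets, each diffeomorphic to $\mathbb R^{n-1}$, meeting the axis at $x=\pm1$.

In both cases $\varphi$ is nondecreasing and $\varphi(x)/x\to\beta_{n,s}$ as $x\to\infty$.

**Corollary 3.** There is a connected family of steady, $2\pi$-periodic vortex patches of the planar Euler equations that joins the layer $\{|y|<R_*\}$, where $2R_*=1+e^{-2R_*}$, to rows of patches shrinking to points. It contains a row of patches that touch at right-angled corners.

Taking $n=3$ and $\alpha=1$ gives the analogous family for a self-gravitating incompressible fluid. I do not claim that $\mathcal C$ is an arc, or that $\tau$ determines the solution.

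### Method

The key idea of [1] is to pose the periodic problem among even, monotone profiles of revolution. Monotonicity supplies compactness, and profiles may vanish, so the class contains both tubes and beads. We use this class for a fixed-point argument in place of minimization.

The new ingredient is the lower bound in (1). It says that $\chi_E$ increases under rotations towards the axis. Our iteration preserves it, and it makes $f^2$ uniformly Lipschitz through the pinch-off.

Representing the periodized kernel by heat kernels follows [2]. The iteration is a version of threshold dynamics (Merriman–Bence–Osher, Caffarelli–Souganidis). Related fixed-point constructions appear in [13, 15].

## 2. The invariant class

Let $P_t$ be the heat semigroup, with kernel $\Gamma_t(z)=(4\pi t)^{-n/2}e^{-|z|^2/4t}$. Set
$$dm=t^{(n-\alpha)/2-1}dt,\qquad w(t)=\min(t^{1/2},t^{-d/2-1}).$$
Then $\int_0^\infty w\,dm<\infty$, and $\int_0^\infty\Gamma_t\,dm=c|z|^{-\alpha}$ for $\alpha>0$.

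For a compact interval $J\subset(0,\infty)$ put $u=u_h=\int_JP_t\chi_E\,dm$. We call $h\in\mathcal X_L\setminus\{0\}$, or $E_h$, a **$J$-solution** if $E=\{u>u(q)\}$. In that case $E/\rho$ is a $J/\rho^2$-solution. We write $J_j\to(0,\infty)$ if $J_j$ eventually contains each compact subinterval. Constants never depend on $J$ or $L$.

Let $\gamma_t$ be the one-dimensional heat kernel and $\theta_t$ its $2L$-periodization. The Dirichlet and Neumann heat kernels of $(0,L)$ are
$$D_t(x,\xi)=\theta_t(x-\xi)-\theta_t(x+\xi)>0,\qquad N_t(x,\xi)=\theta_t(x-\xi)+\theta_t(x+\xi).$$
For $i=0,1$ define the symmetric kernels
$$G^i_t(r,\rho)=(4\pi t)^{-d/2}\int_{S^{d-1}}e^{-|re-\rho\omega|^2/4t}\,\omega_1^i\,d\omega .$$
With $I(\kappa)=\int_{S^{d-1}}e^{-\kappa(1-\omega_1)}d\omega$ we have
$$G^0_t=(4\pi t)^{-d/2}e^{-(r-\rho)^2/4t}I(r\rho/2t).\tag{2}$$
The same formula with $-I'$ in place of $I$ gives $G^0_t-G^1_t$. Since $I\asymp(1+\kappa)^{-(d-1)/2}$ and $0<-I'\le C(1+\kappa)^{-(d+1)/2}$,
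$$0<G^1_t<G^0_t\le \frac{Ct^{-1/2}}{(r\rho)^{(d-1)/2}},\qquad G^0_t-G^1_t\le \frac{Ct^{1/2}}{(r\rho)^{(d+1)/2}},\qquad G^1_t\le \frac{Cr\rho}{t^{d/2+1}}.\tag{3}$$
The positivity of $G^1_t$ and the last bound follow by pairing $\omega$ with $-\omega$. For $t\in[1,2]$ and bounded $r,\rho$ we also have $G^1_t\ge cr\rho$ and $G^0_t-G^1_t\ge c$.

Put $d\mu=f^{d-1}\chi_{\{f>0\}}dx$, $p=-f'$ and $\varpi=x+h'/2$. Translations and the rotation $y_1\partial_x-x\partial_{y_1}$ commute with $P_t$. Applying them to $\chi_E$ gives, at the point $(x,re)$,
$$-\partial_xP_t\chi_E=\int_0^L D_t(x,\xi)\,G^0_t(r,f(\xi))\,p(\xi)\,d\mu(\xi),\tag{4}$$
$$-\partial_rP_t\chi_E=\int_0^L N_t(x,\xi)\,G^1_t(r,f(\xi))\,d\mu(\xi),\tag{5}$$
$$(r\partial_x-x\partial_r)P_t\chi_E=\int_0^\infty[\gamma_t(x-\xi)-\gamma_t(x+\xi)]\,G^1_t(r,f(\xi))\,\varpi(\xi)\,d\mu(\xi).\tag{6}$$
Note that $\varpi\ge0$ on all of $(0,\infty)$. On $(0,L)$ this is (1), and beyond $L$ it follows from $|h'|\le2L$.

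**Lemma 4.** For $h\in\mathcal X_L\setminus\{0\}$ and $\rho>0$, the set $\{u_h>u_h(0,\rho e)\}$ equals $E_{T(\rho,h)}$ for some $T(\rho,h)\in\mathcal X_L$ with value $\rho^2$ at $0$. The map $T$ is continuous.

*Proof.* The function $u$ is smooth and positive, and tends to $0$ as $r\to\infty$. By (4)–(6), for $0\le x\le L$ and $r>0$,
$$u_r<0,\qquad u_x\le0,\qquad ru_x-xu_r\ge0.$$
So the superlevel set has a continuous profile $g$ with $g(0)=\rho$. Where $g>0$, it is smooth and $(g^2)'=-2gu_x/u_r\in[-2x,0]$. Since $u_r<0$, each value $g(x)$ depends continuously on $(\rho,h)$. The uniform Lipschitz bound makes this continuity uniform in $x$. ∎

## 3. A priori estimates

Throughout this section $E$ is a $J$-solution that is not a cylinder, and $J\supset[1,2]$. By (4), $p=u_x/u_r>0$ on $(0,\ell)$.

Evaluate $G^i_t$ at $(f(x),f(\xi))$ and put
$$A(x,\xi)=\int_JD_tG^0_t\,dm,\qquad B(x,\xi)=\int_JN_tG^1_t\,dm.$$
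Differentiating $u(x,f(x)e)=u(q)$ gives
$$\int A(x,\xi)p(\xi)\,d\mu(\xi)=p(x)\int B(x,\xi)\,d\mu(\xi).\tag{7}$$
All $\mu$-integrals in this section are over $(0,\ell)$.

**Lemma 5.** If $L=\pi$, then $R<R_1$ for a constant $R_1=R_1(n,\alpha)$.

*Proof.* Integrating (7) and using the symmetry of $B$ gives $\iint(B-A)\,p(\xi)\,d\mu\,d\mu=0$.

Suppose $R$ is large. By (1), $\ell=\pi$ and $0\le R-f\le\pi^2/R$. Write
$$N_tG^1_t-D_tG^0_t=(N_t-D_t)G^1_t-D_t(G^0_t-G^1_t).\tag{8}$$
The first term is positive, and by (2)–(3) it is at least $cR^{1-d}$ for $t\in[1,2]$. Since $\int_0^\pi D_t\,dx\le Ce^{-t}$, for every $\xi$ we get
$$\int(B-A)\,d\mu(x)\ge c-CR^{-2}\int_0^\infty t^{1/2}e^{-t}dm>0.$$
This is a contradiction. ∎

**Lemma 6.** If $R=1$, then $\ell\le C_0(n,\alpha)$.

*Proof.* **Step 1.** We show that for every $\delta>0$ there is $M$ such that $L\ge3M$ implies $f(2M)<\delta$.

Suppose $f(2M)\ge\delta$. Take $0\le\eta\le1$ supported in $[M,2M]$, equal to $1$ on the middle third, with $|\eta'|\le3/M$. Multiply (7) by $\eta^2/p$, integrate, and symmetrize. The arithmetic-geometric mean inequality gives
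$$\iint A\,\eta(x)\eta(\xi)\,d\mu\,d\mu\le\iint B\,\eta(x)^2\,d\mu\,d\mu.$$
By (8), with integration against $d\mu\,d\mu\,dm$ and $t\in J$, this reads
$$\iiint D_t(G^0_t-G^1_t)\eta(x)\eta(\xi)\le\iiint G^1_t\Big[(N_t-D_t)\eta(x)\eta(\xi)+\tfrac12N_t(\eta(x)-\eta(\xi))^2\Big].\tag{9}$$
The region $t\in[1,2]$, $|x-\xi|\le1$ contributes at least $c(\delta)M$ to the left side.

For $x\in[M,2M]$, the integral $\int_0^L(N_t-D_t)\,d\xi$ is the probability that Brownian motion from $x$ leaves $(0,L)$ by time $t$. It is at most $C\min(1,t/M^2)$, and so is $\int_0^L N_t(\eta(x)-\eta(\xi))^2d\xi$. By (3), the right side of (9) is at most
$$CM\int_0^\infty\min(t^{-1/2},t^{-d/2-1})\min(1,t/M^2)\,dm.$$
The integrand is dominated by $w$, so this is $o(M)$. Hence (9) fails for large $M$.

**Step 2.** Suppose there are solutions with $\ell_j\to\infty$. Lower a unit ball centred above $x=\ell_j-1$ until it touches $\partial E_j$ at a point $z_j$. Put
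$$\Delta_j(t)=P_t\chi_{E_j}(q)-P_t\chi_{E_j}(z_j),\qquad\text{so that}\qquad\int_{J_j}\Delta_j\,dm=0.$$
The interior ball at $q$ and the exterior ball at $z_j$ give $\Delta_j\ge-C\sqrt t$. Since $P_t\chi_{E_j}$ is largest at the origin, (5) and (3) give $\Delta_j\ge-Ct^{-d/2-1}$. Thus $\Delta_j\ge-Cw$.

By Step 1, $P_t\chi_{E_j}(z_j)\to0$ for each $t$. Fatou's lemma now yields $0\ge\int_1^2P_t\chi_{B_1}(q)\,dm$, which is false. ∎

**Lemma 7.** If $R=1$ and $L\ge2C_0$, the central bead $\Omega$ satisfies $B_1\subset\Omega\subset B_{C_0}$ and $|\Omega\setminus B_1|\le CL^{-\alpha-2}$.

*Proof.* The inclusions hold because $x^2+h$ increases from $1$ to $\ell^2$ on $[0,\ell]$.

Split $u=u_0+u_1$, where $u_0$ is generated by $\Omega$. We have $\nabla u_1(0)=0$ and $\int_0^\infty|D^2\Gamma_t(z)|\,dm\le C|z|^{-\alpha-2}$. Summing over the other beads gives $|\nabla u_1|\le CL^{-\alpha-2}$ on $B_{C_0}$.

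On the graph of $f$ we have $ru_x-xu_r=-\varpi u_r$. Apply (5) and (6) to the single bead $\Omega$, and set $B^\pm=\int_J[\gamma_t(x-\xi)\pm\gamma_t(x+\xi)]G^1_t\,dm$. Since $0\le\varpi\le C_0$, we obtain
$$\int B^-(x,\xi)\varpi(\xi)\,d\mu(\xi)=\varpi(x)\int B^+(x,\xi)\,d\mu(\xi)+O(L^{-\alpha-2}).$$
Integrate against $d\mu(x)$ and use $B^+-B^-\ge cf(x)f(\xi)$ and $\int f\,d\mu\ge c$. This gives
$$CL^{-\alpha-2}\ge\int_0^\ell f^d\varpi\,dx=\int_0^\ell xf^d\,dx-\frac1{d+2}=c_d\int_{\Omega\setminus B_1}|x|\,dz.$$
For $1<\rho<\ell$, the set $\Omega\cap\partial B_\rho$ consists of two polar caps. The average of $|x|$ over them is at least its average over $\partial B_\rho$, which is at least $c$. The claim follows. ∎

## 4. The continuum

From now on $L=\pi$, unless we rescale. Define
$$\sigma(R)=\int_0^\infty\big[G^1_t(R,R)-e^{-t}G^0_t(R,R)\big]dm=R^{1-\alpha}\int_0^\infty\big[G^1_t(1,1)-e^{-R^2t}G^0_t(1,1)\big]dm.\tag{10}$$
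By (3), the integrands are $O(w)$, locally uniformly in $R$. The last integral is strictly increasing in $R$. By monotone convergence it is negative for small $R$ and positive for large $R$. So $\sigma$ has a unique zero $R_*$. We may assume $R_1>R_*$. Let $\sigma_J$ denote the first integral restricted to $J$.

Write $\langle f\rangle=\int_{-\pi}^\pi f\cos x\,dx$, and let $\bar f$ be the mean of $f$. Our profiles satisfy
$$\langle f\rangle=2\int_0^\pi|f'|\sin x\,dx\asymp\|f-\bar f\|_1,$$
because $\|f-\bar f\|_1\le C\int_0^\pi|f'|\,x(\pi-x)\,dx$.

Let $\Phi_t(r,\rho)=\int_0^\rho G^0_t(r,a)a^{d-1}da$, so that $\partial_r\Phi_t=-\rho^{d-1}G^1_t$. If $E$ has profile $f$ and $g$ is a second profile, then
$$\begin{aligned}P_t\chi_E(x,g(x)e)={}&\int\theta_t(x-\xi)\big[\Phi_t(g(x),f(\xi))-\Phi_t(\bar g,f(\xi))\big]d\xi\\&+\int\Big(\theta_t(x-\xi)-\frac1{2\pi}\Big)\big[\Phi_t(\bar g,f(\xi))-\Phi_t(\bar g,\bar f)\big]d\xi+\text{const},\end{aligned}\tag{11}$$
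with integrals over a period. Hence, if $f,g\to R>0$ uniformly,
$$\langle P_t\chi_E(\cdot,ge)\rangle=R^{d-1}\big[e^{-t}G^0_t(R,R)\langle f\rangle-G^1_t(R,R)\langle g\rangle\big]+o(\langle f\rangle+\langle g\rangle),\tag{12}$$
locally uniformly in $t\in(0,\infty)$.

**Lemma 8.** If non-cylindrical $J_j$-solutions converge to $Z_R$ with $R>0$, and $J_j\to(0,\infty)$, then $R=R_*$.

*Proof.* Drop the index $j$, and let constants depend on $R$. Put $v=f-\bar f$ and $V_t(x)=P_t\chi_E(x,f(x)e)$. The function $\int_JV_t\,dm$ is constant. To integrate (12) in $t$, we must control large and small times.

For $t\ge1$, (11) and (3) give
$$|V_t(x)-\text{const}|\le Cw(t)\big(|v(x)|+\|v\|_1\big).\tag{13}$$

For $t\le1$, write $\delta v=v(x)-v(\xi)$. Then
$$V_t(x)=\Phi_t(f(x),f(x))-\int\theta_t(x-\xi)\,k_t(x,\xi)\,\delta v\,d\xi,\qquad k_t=\int_0^1\partial_\rho\Phi_t\big(f(x),f(x)-\lambda\,\delta v\big)d\lambda.$$
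By (3), $0<k_t\le Ct^{-1/2}$ and $|\frac d{dr}\Phi_t(r,r)|\le Ct^{1/2}$. Exchanging $x$ and $\xi$ leaves the Gaussian factor in (2) unchanged. Since $\kappa|I'|\le CI$, it follows that
$$|k_t(x,\xi)-k_t(\xi,x)|\le C|\delta v|\,k_t(x,\xi).$$
Put $\mathcal E_t=\iint\theta_tk_t(\delta v)^2$. For $\eta$ of mean zero, symmetrization gives
$$\Big|\int V_t\eta+\frac12\iint\theta_tk_t\,\delta v\,\delta\eta\Big|\le Ct^{1/2}\int|v\eta|+C\|\eta\|_\infty\mathcal E_t.\tag{14}$$

First take $\eta=v$. Since $\|v\|_\infty\to0$, the last term can be absorbed. Integrating over $J$ and using (13), we find
$$\int_{J\cap(0,1)}\mathcal E_t\,dm\le C\|v\|_2^2=o(\langle f\rangle).$$
Next take $\eta=\cos x$. Monotonicity gives $\delta v\,\delta\eta\ge0$, and $\iint\theta_t\,\delta v\,\delta\eta=2(1-e^{-t})\langle f\rangle$. Hence (14) gives $|\langle V_t\rangle|\le Ct^{1/2}\langle f\rangle+C\mathcal E_t$.

Consider the identity $\int_J\langle V_t\rangle\,dm/\langle f\rangle=0$. We have shown that the times outside $[a,1/a]$ contribute at most $C\int_{t\notin[a,1/a]}w\,dm+o(1)$ in absolute value. Apply (12) with $g=f$ on $[a,1/a]$, let $j\to\infty$, and then let $a\to0$. We obtain $\sigma(R)=0$. ∎

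We use the Leray–Schauder–Browder continuation theorem [16] in the following form. Let $\mathcal K$ be a compact convex subset of a Banach space, and let $S:[a,b]\times\mathcal K\to\mathcal K$ be continuous. Then $\{(\rho,h):S(\rho,h)=h\}$ contains a continuum (a compact connected set) meeting both $\rho=a$ and $\rho=b$. We also use that continua in a compact metric space subconverge, in Hausdorff distance, to a continuum.

**Proposition 9.** There is a continuum $\mathcal C\subset\mathcal X_\pi$ containing $0$ and $Z_{R_*}$ and no other cylinder. Each nonzero element is a limit of $J_j$-solutions with $J_j\to(0,\infty)$.

*Proof.* Fix $J\supset[1,2]$ and $0<R_0<R_1$. The set $\mathcal K=\{h\in\mathcal X_\pi:R_0^2\le h(0)\le R_1^2\}$ is compact and convex. Apply the continuation theorem on $[R_0,R_1]\times\mathcal K$ to
$$S_\varepsilon(\rho,h)=(1-\varepsilon)T(\rho,h)+\varepsilon(\rho^2-x^2)_+\qquad(|x|\le\pi).$$
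Fixed points satisfy $h(0)=\rho^2$. Letting $\varepsilon\to0$ gives a continuum $\mathcal C_J$ of $J$-solutions on which $R$ takes every value in $[R_0,R_1]$. By Lemma 5 it contains $Z_{R_1}$.

We claim that $Z_R\in\mathcal C_J$ implies $\sigma_J(R)\ge0$. Take fixed points $f^2$ of $S_\varepsilon$ converging to $R^2$, and write $g^2=T(\rho,f^2)$. Then $g\to R$, and
$$\langle f^2\rangle>(1-\varepsilon)\langle g^2\rangle\ge0.$$
Since $\langle f^2\rangle=(2R+o(1))\langle f\rangle$, and likewise for $g$, we get $\langle f\rangle>0$ and $\limsup\langle g\rangle/\langle f\rangle\le1$. The left side of (12) integrates to zero over $J$, because $g$ describes a level set of $u$. Dividing by $\langle f\rangle$ proves the claim.

Now take $R_0=1/j$, and choose $J_j\supset[1/j,j]$ so large that $\sigma_{J_j}<0$ on $[1/j,R_*-1/j]$. A subsequence of the continua $\mathcal C_{J_j}$ converges to a continuum $\mathcal C'$ containing $0$ and $Z_{R_1}$. By the claim and Lemma 8, all cylinders in $\mathcal C'$ have radius at least $R_*$. They form a closed set $\mathcal Z$.

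Put $\mathcal C=\mathcal C'\setminus\{Z_R:R>R_*\}$. By Lemma 8 and a diagonal argument, $\mathcal C$ is closed. Since $\mathcal C'=\mathcal C\cup\mathcal Z$ is connected, $\mathcal C\cap\mathcal Z=\{Z_{R_*}\}$. Collapsing $\mathcal Z$ to this point retracts $\mathcal C'$ continuously onto $\mathcal C$, so $\mathcal C$ is connected. ∎

This proves Theorem 1(1). Rescaling Lemmas 6 and 7 and passing to the limit proves part (3). It also shows that $\ell\le C_0R$ for the non-cylindrical elements of $\mathcal C$.

For part (2), it suffices to prove the following statement.

**(L)** *If $J_j$-solutions $h_j$ converge to $h\ne0$ and $J_j\to(0,\infty)$, then $\ell_j\to\ell$.*

Indeed, (L) and a diagonal argument make $\ell$ continuous on $\mathcal C\setminus\{0\}$, and $\ell\le C_0R$ handles the point $0$. Thus $\tau$ is continuous on the connected set $\mathcal C$, where it takes the values $\pm1$.

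Clearly $\liminf\ell_j\ge\ell$. If (L) fails, there is therefore $\ell'\in(\ell,\pi]$ such that, along a subsequence,
$$\text{every point }(x,0)\text{ with }\ell<x<\ell'\text{ is a limit of points of }\partial E_j.\tag{15}$$
We exclude this in each of the next two sections.

## 5. The potential case: $\alpha<n$

Up to a positive constant factor,
$$U(z)=\int_0^\infty[P_t\chi_E(z)-P_t\chi_E(q)]\,dm.$$
This follows from Fubini's theorem, after pairing $z'$ with $-z'$ when $\alpha=0$. By (3)–(5), the integrand is bounded by $C\min(1,t^{-d/2-1})$ for bounded $z$ and $R$. This bound is $m$-integrable. So in the situation of (L), $u_j-u_j(q_j)\to U$ locally uniformly.

It follows that $U\ge0$ on $E$ and $U\le0$ on its complement. By (5), $U$ is strictly decreasing in $r$. Hence $E=\{U>0\}$, and $E$ is an equilibrium.

If $E$ is not a cylinder, (4) shows that $U$ is strictly decreasing in $x\in(0,\pi)$. This excludes (15), which would force $U(x,0)=0$ on an interval.

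If $\alpha<n-1$, the bound $|\nabla P_t\chi_E|\le Ct^{-1/2}$ gives $U\in C^1$. By (4) and (5), $\nabla U\ne0$ on $\partial E$ away from touching points. This proves part (5).

**The neck for $\alpha=n-2$.** The mechanism is the growth of a quadratic coefficient, familiar from the unstable obstacle problem [15, 17]. Here $dm=dt$ and $-\Delta U=\chi_E$. Suppose $\tau=0$, and move the touching point to the origin. The times $t\in[1,2]$ in (4) and (5) give, for small $\rho$,
$$U(\rho,0)\ge c\rho^2,\qquad U(0,\rho e)\le-c\rho^2.\tag{16}$$
Let $\mathcal N$ be the Newtonian kernel. Since $E=-E$ and $U(0)=0$,
$$U(z)=\int_{E\cap B_1}\big[\tfrac12\mathcal N(z'-z)+\tfrac12\mathcal N(z'+z)-\mathcal N(z')\big]dz'+O(|z|^2).$$
The region $|z'|<2|z|$ contributes $O(|z|^2)$. Elsewhere we expand to second order in $z$, with total error $O(|z|^2)$. The resulting quadratic form is harmonic and has the symmetries of $E$, so it is a multiple of $Q(z)=(n-1)x^2-|y|^2$. Explicitly,
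$$U(z)=k(|z|)Q(z)+O(|z|^2),\qquad k(\rho)=c\int_{E\cap(B_1\setminus B_{2\rho})}\frac{Q(z')}{|z'|^{n+2}}\,dz',\quad c>0.$$
By monotonicity, $E\cap\partial B_\rho$ consists of two polar caps of some angular radius $\vartheta(\rho)\in(0,\pi/2)$. The integral of $Q$ over such caps is positive, so $k$ increases as $\rho\downarrow0$.

Suppose $k$ is bounded. Then $U=O(|z|^2)$, and interior estimates give $\nabla U=O(|z|)$. By (16), $\vartheta$ stays away from $0$ and $\pi/2$. This makes $k$ diverge logarithmically, a contradiction.

Hence $k\to\infty$, and $Q(z)=o(|z|^2)$ on $\partial E$. This proves part (4) for $\alpha=n-2$.

**Proof of Corollary 3.** Take $n=2$ and $\alpha=0$. With stream function $U$, we have
$$\operatorname{div}(\chi_E\nabla^\perp U)=\operatorname{div}\nabla^\perp(U_+)=0,$$
so the patch is steady. Here $G^i_t(R,R)=\gamma_t(0)+(-1)^i\gamma_t(2R)$, and therefore $\sigma(R)=R-\frac12(1+e^{-2R})$. The remaining assertions follow from Theorem 1. ∎

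## 6. Fractional mean curvature: $\alpha=n+s$

Normalize $m$ so that $\int_0^\infty\Gamma_t\,dm=|z|^{-n-s}$. For a ball $B$ let
$$\operatorname{Per}_s(F;B)=\frac12\iint_{(B^c\times B^c)^c}\frac{|\chi_F(z)-\chi_F(z')|}{|z-z'|^{n+s}}\,dz\,dz'.$$
For a limit set $F$, the boundary $\partial F$ means the set of points all of whose neighbourhoods meet both $F$ and $F^c$ in positive measure. We use three known results.

**(A)** Suppose $\operatorname{Per}_s(F;B)\le\operatorname{Per}_s(F';B)+\Lambda|F\triangle F'|$ whenever $F\triangle F'\Subset B$. At each point of $\partial F\cap B$, blow-ups subconverge to a nontrivial minimizing cone. If this cone is a half-space, $\partial F$ is $C^1$ near the point [18, 19]. A nontrivial minimizing cone of the form $C\times\mathbb R^{n-2}$ is a half-space [18, 20].

**(B)** Suppose a graph is locally Lipschitz in a domain, and its fractional mean curvature there equals $g$ in the weak sense. If $g$ is Lipschitz, the graph is $C^{2,\beta}$ for some $\beta>0$. If $g\in C^{k,\beta}$ with $k\ge1$, the graph is $C^{k+1,\beta}$ [21, Theorem 1.5].

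**(C)** If $F$ is stationary for $\operatorname{Per}_s-H|\cdot|$ under inner variations near a point, its blow-up limits there are cones. If $H=0$, $F$ is stationary everywhere, and $\operatorname{Per}_s(F;B_\rho)\le C\rho^{n-s}$, its blow-down limits are cones. Both are consequences of the monotonicity formula for stationary sets [22, §6].

### Compactness

Call $F_j=\{|y|<\varphi_j(x)\}$ an *approximating sequence* for $(F,H)$ if:

* the $F_j$ are axial translates of $J_j$-solutions with half-periods bounded below, and $J_j\to(0,\infty)$;
* $F_j\to F$ in $L^1_{\rm loc}$;
* $H_j\to H\in\mathbb R$, where $H_j$ is the constant value of $K_j*(1-2\chi_{F_j})$ on $\partial F_j$, and $K_j=\int_{J_j}\Gamma_t\,dm$.

Evaluating at $q$ and using $B_R\subset E\subset Z_R$, we see that every $J$-solution satisfies
$$0\le H_j\le CR^{-s}.\tag{17}$$
Thus every nonzero element of $\mathcal C$ has an approximating sequence.

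**Lemma 10.** For an approximating sequence, if $z_j\in\partial F_j$ and $z_j\to z$, then $z\in\partial F$.

*Proof.* Suppose $|F\cap B_{4a}(z)|=0$. Locally, $\partial F_j$ is generated by a bounded number of monotone arcs, so its $\delta$-neighbourhood has volume $O(\delta)$. For a fixed small $\delta$ and large $j$, there is therefore a ball of radius $\delta$ in $B_a(z)\setminus\overline{F_j}$. Slide it towards $z_j$ until it first touches $\partial F_j$, at a point $z_j'\in B_{2a}(z)$.

The function $1-2P_t\chi_{F_j}(z_j')$ is at least $-C\min(\sqrt t,1)$, which is $m$-integrable. For all sufficiently small $t$, its lower limit as $j\to\infty$ is at least $1/2$. Since $m$ has infinite mass near $0$, Fatou's lemma gives $H_j\to+\infty$, a contradiction.

If $F$ has full measure near $z$, the same argument gives $H_j\to-\infty$. ∎

Lemma 10 excludes (15), so (L) and Theorem 1(2) follow.

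**Lemma 11.** Consider an approximating sequence with limit profile $\varphi$. Let $z_0=(x_0,y_0)\in\partial F$ satisfy one of the following conditions.

* (a) $y_0\ne0$, and the $\varphi_j$ are monotone in a fixed neighbourhood of $x_0$.
* (b) $y_0\neq0$, and in a fixed neighbourhood of $x_0$ the $\varphi_j$ are even about $x_0$ and monotone on each side. Moreover, $\lim_j\varphi_j(x_0)=\varphi(x_0\pm)=|y_0|$.
* (c) $y_0=0$, the $\varphi_j$ are monotone in a fixed neighbourhood of $x_0$, and there $\varphi$ vanishes on one side of $x_0$ and is positive on the other.

Then $\partial F$ is smooth near $z_0$, and $H_s=H$ there.

*Proof.* **Graph representation.** Choose orthonormal coordinates $(\zeta,b)\in\mathbb R^{n-1}\times\mathbb R$ centred at $z_0$. The $b$-axis is the outward diagonal between the axial and radial directions in (a), the radial direction in (b), and the outward axial direction in (c).

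There is a box $\mathcal Q=\{|\zeta|<2a,\ |b|<2\rho\}$ such that, for large $j$,
$$F_j\cap\mathcal Q=\{b<\psi_j(\zeta)\}\cap\mathcal Q,\qquad|\psi_j|\le\rho.$$
This follows from monotonicity, together with Lemma 10 in case (c). In case (a), the $\psi_j$ are uniformly Lipschitz. Extend $\psi_j$ by zero, let $W_j$ be its subgraph, and assume $\psi_j\to\psi$ a.e.

For $|\zeta|<a$, the $K_j$-curvature of $W_j$ is
$$2\int_{\mathbb R^{n-1}}\int_0^{\psi_j(\zeta)-\psi_j(\zeta')}K_j(\zeta-\zeta',b)\,db\,d\zeta'=H_j+\Theta_j(\zeta,\psi_j(\zeta)),\tag{18}$$
where $\Theta_j=2K_j*(\chi_{F_j}-\chi_{W_j})$. Since $F_j=W_j$ in $\mathcal Q$, the $\Theta_j$ converge locally uniformly in $\mathcal Q$ to a smooth function $\Theta$.

**Almost minimality.** We use the calibration of Cabré and Pagliari [23]. Let $B$ be a small ball about $z_0$, and let $\operatorname{Per}^j$ be the perimeter in $B$ with kernel $K_j$. Put $\phi=\psi_j(\zeta)-b$. For any set $W$,
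$$|\chi_W(z)-\chi_W(z')|\ge\operatorname{sgn}(\phi(z)-\phi(z'))\,(\chi_W(z)-\chi_W(z')),$$
with equality for $W=W_j$. So if $W\triangle W_j\subset B$,
$$\operatorname{Per}^j(W)-\operatorname{Per}^j(W_j)\ge\int(\chi_W-\chi_{W_j})(z)\int\operatorname{sgn}(\phi(z)-\phi(z'))K_j(z-z')\,dz'\,dz.$$
The inner integral equals (18), so the right side is at least $-C|W\triangle W_j|$. Replacing $W_j$ by $F_j$ outside $\mathcal Q$ changes the left side by at most $C|W\triangle W_j|$. Thus $F_j$ satisfies the hypothesis of (A) for $\operatorname{Per}^j$, with $\Lambda$ independent of $j$.

Given a competitor $F'$ for $F$, test with $(F'\cap B)\cup(F_j\setminus B)$. Apply Fatou's lemma to $F_j$ and dominated convergence to the competitors; the kernel $|z-z'|^{-n-s}$ is integrable on $B\times B^c$. This shows that $F$ satisfies the hypothesis of (A).

**Lipschitz regularity.** In case (b), a blow-up cone is invariant under $n-2$ translations, so it is a half-space. In case (c), it is a circular cone contained in a half-space. It must be that half-space, since otherwise its fractional mean curvature would be positive. In both cases, symmetry forces the normal to be the $b$-axis. By (A), $\psi$ is $C^1$ near $0$. So $\psi$ is Lipschitz near $0$ in all three cases.

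**Smoothness.** Multiply (18) by a test function $\eta$ and symmetrize. The integrand is dominated by $C|\zeta-\zeta'|^{1-n-s}|\eta(\zeta)-\eta(\zeta')|$, which is integrable. In the limit, the graph of $\psi$ has weak fractional mean curvature $H+\Theta(\zeta,\psi(\zeta))$. Iterating (B) gives $\psi\in C^\infty$ near $0$. The equation then holds pointwise, and it says that $H_s=H$ on $\partial F$. ∎

For $h\in\mathcal C\setminus\{0\}$, every boundary point other than a touching point falls under Lemma 11. Hence $E_h$ is an equilibrium.

**Lemma 12.** Suppose $\{|y|<\beta|x|\}$, with $\beta\in[0,\infty]$, has an approximating sequence with $H=0$ whose half-periods tend to infinity. Suppose the neck plane of each $F_j$ is $x=0$, and $\operatorname{dist}(0,\partial F_j)\to0$. Then $\beta=\beta_{n,s}$.

*Proof.* Lemma 10 gives $0<\beta<\infty$. Lemma 11(a) gives $H_s=0$ away from the vertex. The conclusion follows from the uniqueness of $\beta_{n,s}$. ∎

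### The singular neck

Suppose $\tau=0$, and move the touching point to the origin. By monotonicity, $\partial E\cap B_\rho$ has area $O(\rho^{n-1})$. Hence $\operatorname{Per}_s(E;B_\rho)\le C\rho^{n-s}$.

The first variation of $\operatorname{Per}_s-H|\cdot|$ vanishes for vector fields supported away from the touching points. Cutting off a smooth field in $B_\rho$ changes its first variation by at most
$$C\rho^{-1}\big(\operatorname{Per}_s(E;B_\rho)+\rho^n\big)=O(\rho^{n-1-s})\to0.$$
So $E$ is stationary across the origin.

By Helly's selection theorem and (C), every blow-up sequence subconverges to a cone $\{|y|<\beta|x|\}$. Dilation by $1/\rho$ multiplies $H_j$ by $\rho^s$. A diagonal argument therefore gives the hypotheses of Lemma 12, and $\beta=\beta_{n,s}$. The rescaled profiles are monotone, so they converge pointwise. This completes the proof of Theorem 1. ∎

### Proof of Theorem 2

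**The catenoid.** By Theorem 1(2), there are elements of $\mathcal C$ with $\tau=1/j$. Their bulge radii lie between $\pi/C_0$ and $R_1$. Approximate them by $J$-solutions with neck radii $0<a_j\to0$, taking $J$ so large that $J/a_j^2\supset[1/j,j]$. Move the centre of the neck to the origin and dilate by $1/a_j$.

By (17) and Helly's theorem, a subsequence is an approximating sequence with $H=0$. Its limit is $F=\{|y|<\varphi(|x|)\}$, where $\varphi$ is nondecreasing with values in $[1,\infty]$.

Since $(0,e)\in\partial F_j$, Lemma 10 gives $(0,e)\in\partial F$, and hence $\varphi(0+)=1$. Lemma 11(b) applies on the neck, and Lemma 11(a) applies at every other boundary point. So $\partial F$ is smooth and $H_s=0$. Its generating curve avoids the axis, so it is diffeomorphic to $\mathbb R\times S^{n-2}$.

**The two-sheeted surface.** Repeat the construction with $\tau=-1/j$, dilating so that the gap between the beads is $[-1,1]$. The limit profile vanishes on $[0,1)$. By Lemma 10, $(1,0)\in\partial F$, so the profile is positive on $(1,\infty)$. Lemma 11(c) applies at $(\pm1,0)$, and Lemma 11(a) applies at every other boundary point. Each sheet is generated by a monotone curve starting on the axis, so it is diffeomorphic to $\mathbb R^{n-1}$.

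**Asymptotics.** In both cases $F$ is stationary, and monotonicity gives $\operatorname{Per}_s(F;B_\rho)\le C\rho^{n-s}$. By (C), each blow-down limit is a cone $\{|y|<\beta|x|\}$. A diagonal argument and Lemma 12 give $\beta=\beta_{n,s}$. Therefore $\varphi$ is finite everywhere and $\varphi(x)/x\to\beta_{n,s}$. ∎

## References

1. J. Dávila, M. del Pino, S. Dipierro, E. Valdinoci, *Nonlocal Delaunay surfaces*, Nonlinear Anal. 137 (2016).
2. X. Cabré, G. Csató, A. Mas, *Existence and symmetry of periodic nonlocal-CMC surfaces via variational methods*, J. Reine Angew. Math. 804 (2023).
3. J. Seo, arXiv:2609.32588 and arXiv:2610.08556.
4. X. Cabré, M. M. Fall, J. Solà-Morales, T. Weth, *Curves and surfaces with constant nonlocal mean curvature: meeting Alexandrov and Delaunay*, J. Reine Angew. Math. 745 (2018).
5. X. Cabré, M. M. Fall, T. Weth, *Delaunay hypersurfaces with constant nonlocal mean curvature*, J. Math. Pures Appl. 110 (2018).
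6. X. Cabré, M. M. Fall, T. Weth, *Near-sphere lattices with constant nonlocal mean curvature*, Math. Ann. 370 (2018).
7. J. Dávila, M. del Pino, J. Wei, *Nonlocal s-minimal surfaces and Lawson cones*, J. Differential Geom. 109 (2018).
8. C. Gambicchia, M. Novaga, M. Talluri, *Rotationally symmetric fractional minimal surfaces*, arXiv:2611.32252.
9. R. T. Pierrehumbert, S. E. Widnall, *The structure of organized vortices in a free shear layer*, J. Fluid Mech. 102 (1981).
10. P. G. Saffman, R. Szeto, *Structure of a linear array of uniform vortices*, Stud. Appl. Math. 65 (1981).
11. Z. Hassainia, N. Masmoudi, M. H. Wheeler, *Global bifurcation of rotating vortex patches*, Comm. Pure Appl. Math. 73 (2020).
12. C. García, S. V. Haziot, *Global bifurcation for corotating and counter-rotating vortex pairs*, arXiv:2204.11327.
13. D. Huang, J. Tong, *Steady contiguous vortex-patch dipole solutions of the 2D incompressible Euler equation*, Arch. Ration. Mech. Anal. (2025).
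14. D. Huang, J. Tong, X. Zheng, *Uniformly rotating vortex patches with 90-degree corners*, arXiv:2608.13134.
15. J. Andersson, G. S. Weiss, *Cross-shaped and degenerate singularities in an unstable elliptic free boundary problem*, J. Differential Equations 228 (2006).
16. F. E. Browder, *On continuity of fixed points under deformations of continuous mappings*, Summa Brasil. Math. 4 (1960).
17. J. Andersson, H. Shahgholian, G. S. Weiss, *Uniform regularity close to cross singularities in an unstable free boundary problem*, Comm. Math. Phys. 296 (2010).
18. L. Caffarelli, J.-M. Roquejoffre, O. Savin, *Nonlocal minimal surfaces*, Comm. Pure Appl. Math. 63 (2010).
19. M. C. Caputo, N. Guillen, *Regularity for non-local almost minimal boundaries and applications*, arXiv:1003.2470. See also A. Figalli, N. Fusco, F. Maggi, V. Millot, M. Morini, Comm. Math. Phys. 336 (2015), §3.
20. O. Savin, E. Valdinoci, *Regularity of nonlocal minimal cones in dimension 2*, Calc. Var. PDE 48 (2013).
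21. M. M. Fall, *Regularity results for nonlocal equations and applications*, Calc. Var. PDE 59 (2020); arXiv:1806.09139.
22. V. Millot, Y. Sire, K. Wang, *Asymptotics for the fractional Allen–Cahn equation and stationary nonlocal minimal surfaces*, Arch. Ration. Mech. Anal. 231 (2019).
23. X. Cabré, *Calibrations and null-Lagrangians for nonlocal perimeters and an application to the viscosity theory*, and V. Pagliari, *Halfspaces minimise nonlocal perimeter: a proof via calibrations*, both in Ann. Mat. Pura Appl. 199 (2020).
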